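\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Defn}[Thm]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\on}{\overline{n}}
\DeclareMathOperator{\Sym}{Sym}

\title[Permutation invariant averages on Cartesian powers]{Permutation invariant averages on Cartesian powers and dimension-free estimates for spherical maximal functions}
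\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the finite connected graphs whose Cartesian powers satisfy a dimension-free spherical maximal inequality. This settles a problem of Harrow, Kolla and Schulman and two questions of Greenblatt. If the size of a sphere in the graph does not depend on its center, then the inequality holds on $\ell^p$ for every $p>1$. For all other graphs the spherical and the ball maximal operators have exponentially growing norms for every $p<\infty$, and we find the exact rates. The positive result follows from a dimension-free bound for the supremum over all permutation invariant averages on powers of an arbitrary finite group. As a complement, we show that the discrete spherical maximal theorem of Magyar, Stein and Wainger is dimension-free in its whole range of exponents.
\end{abstract}

\maketitle
\tableofcontents

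\section{Introduction}
\subsection{Statements of the results}
\begin{Defn}
Let $\Gamma$ be a finite connected graph with vertex set $X$, path metric $\rho$ and diameter $D\ge1$.
\begin{itemize}
\item \textbf{Cartesian power}: $\Gamma^d$ is the set $X^d$ with the metric $\rho_d(x,y)=\sum_{i=1}^d\rho(x_i,y_i)$. Its spheres and closed balls are denoted by $S_r(x)$ and $B_r(x)$.
\item \textbf{Maximal functions}: for $f:X^d\to\C$ we put
\[
\cS_*^df(x)=\max_{r:\,S_r(x)\neq\emptyset}\Big|\E_{y\in S_r(x)}f(y)\Big|,\qquad
\cM_*^df(x)=\max_{r\ge0}\Big|\E_{y\in B_r(x)}f(y)\Big|,
\]
where $\E$ is the average over a finite set. Clearly $\cM_*^df\le\cS_*^df$.
\item \textbf{Sphere regularity}: $\Gamma$ is \textit{sphere regular} if for every $j$ the number $s_j=|\{y\in X:\rho(x,y)=j\}|$ does not depend on $x\in X$.
\end{itemize}
\end{Defn}
Vertex-transitive graphs, distance-regular graphs and regular graphs of diameter two are all sphere regular. Our main result is the following dichotomy.

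\begin{Thm}\label{dichotomy}
Let $\Gamma$ be a finite connected graph.
\begin{itemize}
\item If $\Gamma$ is sphere regular, then for every $p\in(1,\infty]$
\[
\sup_{d\in\N}\|\cS_*^d\|_{\ell^p(X^d)\to\ell^p(X^d)}<\infty.
\]
\item If $\Gamma$ is not sphere regular, then for every $p\in[1,\infty)$ there is $\gamma>1$ such that for all $d\in\N$
\[
\|\cS_*^d\|_{\ell^p(X^d)\to\ell^p(X^d)}\ge\|\cM_*^d\|_{\ell^p(X^d)\to\ell^p(X^d)}\ge\gamma^d.
\]
\end{itemize}
\end{Thm}

The rate of growth can be read off from $\Gamma$ itself. For $z>0$ consider the stochastic matrix
\[
P_z(x,y)=\frac{z^{\rho(x,y)}}{Z_x(z)},\qquad Z_x(z)=\sum_{y\in X}z^{\rho(x,y)},\qquad x,y\in X.
\]
\begin{Thm}\label{rate}
For every finite connected graph and every $p\in[1,\infty)$ we have
\[
\lim_{d\to\infty}\|\cS_*^d\|_{p\to p}^{1/d}=\sup_{z>0}\|P_z\|_{p\to p},\qquad
\lim_{d\to\infty}\|\cM_*^d\|_{p\to p}^{1/d}=\sup_{0<z\le1}\|P_z\|_{p\to p}.
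\]
\end{Thm}

In the first part of Theorem \ref{dichotomy} the only relevant property of $\rho_d$ is its symmetry in the coordinates. For sphere regular $\Gamma$ let $\mathcal W_d$ be the family of all nonempty permutation invariant subsets of $\{0,\ldots,D\}^d$. For $W\in\mathcal W_d$ let $\cM_Wf(x)$ be the average of $f$ over
\[
\big\{y\in X^d:\big(\rho(x_1,y_1),\ldots,\rho(x_d,y_d)\big)\in W\big\}.
\]
These sets include the balls and spheres of every metric obtained by applying a 1-symmetric norm to the vector of distances.

\begin{Thm}\label{all sets}
If $\Gamma$ is sphere regular and $p\in(1,\infty]$, then for all $d\in\N$ and $f:X^d\to\C$
\[
\Big\|\max_{W\in\mathcal W_d}|\cM_Wf|\Big\|_p\lesssim_{|X|,p}\|f\|_p.
\]
If in addition the matrices $(\mathbf 1_{\rho(x,y)=j})_{x,y\in X}$, $0\le j\le D$, commute, then the implied constant depends only on $D$ and $p$.
\end{Thm}
The second statement applies to distance-regular graphs and to Cayley graphs of abelian groups. The first one is a consequence of the next theorem, in which no metric appears.

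\begin{Thm}\label{groups}
Let a finite group $H$ act on a finite set $X$. For a probability measure $\mu$ on $H^d$ put
\[
\cA_\mu f(x)=\sum_{g\in H^d}\mu(g)f(g_1x_1,\ldots,g_dx_d).
\]
Then for all $p\in(1,\infty]$, $d\in\N$ and $f:X^d\to\C$ we have
\[
\Big\|\sup_\mu|\cA_\mu f|\Big\|_p\lesssim_{|H|,p}\|f\|_p,
\]
where the supremum runs over all $\mu$ invariant under permutations of the coordinates.
\end{Thm}
The group need not be abelian, and $\mu$ need not be invariant under inversion.

We take from the work of Niksiński \cite{Ni} on 1-symmetric convex bodies the idea that permutation invariance can replace product structure. An invariant set is a union of orbits \cite[Section 8]{Ni}. An average over $\Sym(d)$ may be inserted at no cost in order to pass to fewer coordinates \cite[Section 6.1]{Ni}. Sizes of sets can be compared by counting moves between them \cite[Sections 3 and 4]{Ni}. In \cite{Ni} these devices are combined with the Fourier transform on $\Z^d$ and give bounds for $p\ge2$.

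For a general graph the spherical averages do not commute, so they have no common multiplier. Instead we insert the average over $\Sym(d)$ three times. A random \textit{partition} of the coordinates separates the non-commuting operators (Lemma \ref{blocks}). A random \textit{ordering} turns Ces\`aro means into ergodic averages, which gives access to all $p>1$ (Lemma \ref{cesaro}). A random \textit{matching} yields the decay of the one multiplier that remains (Lemma \ref{decay}).

Our last result concerns an infinite factor. For $d\ge5$, $n\in\N$ and $f:\Z^d\to\C$ let $\cE_nf(x)$ be the average of $f(x-y)$ over $y\in\Z^d$ with $|y|^2=n$.
\begin{Thm}\label{lattice}
For every $p\in(1,\infty]$ we have
\[
\sup_{\substack{d\ge5,\\ d/(d-2)<p}}\Big\|\sup_{n\in\N}|\cE_n|\Big\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)}<\infty.
\]
\end{Thm}
The condition $p>d/(d-2)$ is necessary \cite{MSW}. The proof of Theorem \ref{lattice} is independent of the others. It has in common with them an interpolation between positivity near $p=1$ and rapid decay at $p=2$, but it uses the circle method and relies on \cite{HNW,MSW,MSzW2}.

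\subsection{Known results}
\subsubsection{Cartesian powers of graphs}
Harrow, Kolla and Schulman \cite{HKS} proved a dimension-free $\ell^2$ bound for $\cS_*^d$ on the hypercube, that is for $\Gamma=K_2$. They conjectured that the same is true for every finite connected graph, with a constant depending on the graph. The subsequent progress was as follows.
\begin{itemize}
\item Krause \cite{Kr} extended the bound for the hypercube to all $p>1$.
\item Greenblatt, Kolla and Krause \cite{GKK} treated the complete graphs $K_m$, with a constant depending on $m$ and $p$. Gao and Xu \cite{GX} obtained an operator-valued version of this result.
\item Greenblatt \cite{Gr} showed that the conjecture cannot hold for all graphs. The norms grow exponentially whenever some vertex is not a farthest point from any vertex, for instance for trees on at least three vertices. For sphere regular graphs he noted the bound $(dD+1)^{1/p}$.
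\item In \cite[Question 1]{Gr} he asked which graphs exhibit exponential growth, and suggested that these are exactly the graphs that are not sphere regular. In \cite[Question 2]{Gr} he asked for the rate of growth of the ball maximal operator in his examples.
\end{itemize}
Theorems \ref{dichotomy} and \ref{rate} answer both questions. They also show that no intermediate growth occurs, so the conjecture of \cite{HKS} holds precisely for sphere regular graphs. To our knowledge, dimension-free bounds were previously available only for complete graphs and their powers.

The closest predecessor of Theorems \ref{all sets} and \ref{groups} is \cite[Theorem 1.5]{NW} of Niksiński and Wróbel. It bounds, for $p\ge2$, the maximal function over orbits in $\{-K,\ldots,K\}^d\subseteq\Z^d$ in which every nonzero absolute value occurs at most $d/(2K)$ times.

\subsubsection{Euclidean spheres in $\Z^d$}
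Magyar, Stein and Wainger \cite{MSW} proved that for fixed $d\ge5$ the operator $\sup_n|\cE_n|$ is bounded on $\ell^p(\Z^d)$ if and only if $p>d/(d-2)$. Mirek, Szarek and Wróbel \cite{MSzW1} obtained dimension-free bounds for dyadic radii and $p\ge2$. Stein's question on discrete Euclidean balls was recently answered by Jin and Su \cite{JS} and by Hormozi, Niksiński and Wróbel \cite{HNW}. The latter paper also proves Theorem \ref{lattice} for $p\ge2$ and leaves the range $p<2$ open. What was missing is an estimate at large radii, which we supply in Section \ref{sec lattice}.

\subsection{Questions}
For sphere regular $\Gamma$ a point mass shows that $\|\cS_*^d\|_{1\to1}\ge dD+1$, so $p=1$ has to be excluded. Point masses on cycles show that the constant in Theorem \ref{all sets} must grow with $D$, already for $d=1$. We do not know the answers to the following.
\begin{Que}
Is $\sup_d\|\cS_*^d\|_{p\to p}$ bounded in terms of $D$ and $p>1$ alone, for all sphere regular graphs?
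\end{Que}
\begin{Que}
Is the weak type $(1,1)$ constant of $\cS_*^d$ of order $\sqrt d$ for every sphere regular graph?
\end{Que}

\subsection{Notation}
We put $\N=\{1,2,\ldots\}$, $\N_0=\N\cup\{0\}$, $[N]=\{1,\ldots,N\}$ and $e(t)=e^{2\pi it}$. The permutation groups of $[d]$ and of $X$ are $\Sym(d)$ and $\Sym(X)$. The relation $A\lesssim_\delta B$ means that $A\le CB$ with $C$ depending only on $\delta$. No implied constant depends on $d$. The norm of an operator on $\ell^p$ is $\|\cdot\|_{p\to p}$. For a sequence $(a_k)$ we write $\Delta a_k=a_{k+1}-a_k$. By interpolation we always mean the Riesz--Thorin theorem, applied after linearizing the supremum.

\section{Basic definitions and reductions}
Let $X$ be a countable set. A nonnegative kernel $A$ on $X\times X$ is \textit{doubly stochastic} if all its rows and columns sum to $1$. The operator $Af(x)=\sum_yA(x,y)f(y)$ is then a contraction on every $\ell^p(X)$.

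\begin{Defn}\label{orbit}
Let $A_0,\ldots,A_K$ be doubly stochastic kernels. For $\on=(n_0,\ldots,n_K)\in\N_0^{K+1}$ with sum $d$ let $O(\on)$ be the set of words $w\in\{0,\ldots,K\}^d$ in which each letter $j$ occurs $n_j$ times. We define
\[
\cD_{\on}=\E_{w\in O(\on)}A_{w_1}\otimes\cdots\otimes A_{w_d},\qquad
C_p(A_0,\ldots,A_K)=\sup_{d\in\N}\Big\|\max_{\on}|\cD_{\on}|\Big\|_{p\to p}.
\]
\end{Defn}
The sets $O(\on)$ are the orbits of $\Sym(d)$ on words. Hence a random element of $O(\on)$ whose law is permutation invariant is uniformly distributed.

For a sphere regular graph we use the symmetric doubly stochastic kernels
\begin{equation}\label{distance kernels}
A_j(x,y)=s_j^{-1}\mathbf 1_{\rho(x,y)=j},\qquad 0\le j\le D.
\end{equation}
\begin{Lem}\label{reduction}
Let $\Gamma$ be sphere regular and let $\cD_{\on}$ correspond to \eqref{distance kernels}.
\begin{itemize}
\item Every $\cM_W$ with $W\in\mathcal W_d$ is a convex combination of the operators $\cD_{\on}$.
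\item Every $\cD_{\on}$ equals $\cA_\mu$ for a permutation invariant probability measure $\mu$ on $\Sym(X)^d$.
\end{itemize}
\end{Lem}
\begin{proof}
For $w\in O(\on)$ there are exactly $\prod_js_j^{n_j}$ points $y$ with $\rho(x_i,y_i)=w_i$ for all $i$. This number depends neither on $x$ nor on $w\in O(\on)$. Thus $\cM_{O(\on)}=\cD_{\on}$, and the first claim follows since $W$ is a disjoint union of orbits.

By the Birkhoff--von Neumann theorem a doubly stochastic matrix is a convex combination of permutation matrices. So $A_jf(x)=\sum_g\mu_j(g)f(gx)$ for a probability measure $\mu_j$ on $\Sym(X)$. It remains to take $\mu=\E_{w\in O(\on)}\mu_{w_1}\otimes\cdots\otimes\mu_{w_d}$.
\end{proof}

\section{Maximal function for two letters}\label{sec two}
In this section $Y$ is a countable set with a measure $\nu$ that gives each point positive finite mass. We fix $m\ge2$ and commuting measure preserving bijections $T_1,\ldots,T_d$ of $Y$ with $T_i^m=\mathrm{id}$. For $I\subseteq[d]$ and $0\le k\le d$ put
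\[
T^I=\prod_{i\in I}T_i,\qquad \cT_kF=\E_{I\subseteq[d],\,|I|=k}F\circ T^I.
\]
\begin{Prop}\label{two letters}
For every $p\in(1,\infty]$ we have
\[
\Big\|\max_{0\le k\le d}|\cT_kF|\Big\|_{L^p(\nu)}\lesssim_{m,p}\|F\|_{L^p(\nu)}.
\]
\end{Prop}
For $m=2$ this amounts to the theorem of \cite{HKS,Kr}. For $m>2$ the operators $\cT_k$ need not be self-adjoint. Playing Ces\`aro means against differences of high order is the scheme of Stein \cite{St1} and of Nevo and Stein \cite{NS}, which is also followed in \cite{HKS,Kr,GKK}. We obtain both of its inputs from permutation invariance.

\subsection{Bounds for the multiplier}
Let $U_m$ be the group of $m$-th roots of unity. The space $L^2(\nu)$ is the orthogonal sum of the joint eigenspaces $\{F:F\circ T_i=\omega_iF\text{ for all }i\}$, $\omega\in U_m^d$. On such a space $\cT_k$ is multiplication by
\[
\beta_k(\omega)=\E_{|I|=k}\prod_{i\in I}\omega_i.
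\]
Let $N(\omega)=d-\max_{\zeta\in U_m}|\{i:\omega_i=\zeta\}|$ and $c_m=(1-\cos(\pi/m))/12$.

\begin{Lem}\label{decay}
For all $\omega\in U_m^d$ and $0\le k\le d/2$ we have $|\beta_k(\omega)|\le e^{-c_mkN(\omega)/d}$.
\end{Lem}
\begin{proof}
We may assume that $k\ge1$. First we find a union $E$ of level sets of $\omega$ with
\[
N(\omega)/3\le|E|\le d/2.
\]
If the largest level set has at least $d/3$ elements, we take the smaller of this set and its complement. Otherwise we add level sets one at a time until their union has size in $[d/3,2d/3]$, and take the smaller of the union and its complement.

A uniform $k$-element set $I$ can be sampled in three steps. Choose a uniform matching of $[d]$ with $\lfloor d/2\rfloor$ pairs, then $k$ of its pairs uniformly, and then one element of each chosen pair by a fair coin. The last step produces a factor $(\omega_a+\omega_b)/2$ for each chosen pair $\{a,b\}$. This factor has modulus at most $\cos(\pi/m)$ if exactly one of $a,b$ lies in $E$. Let $V$ be the number of such pairs in the matching. Applying Maclaurin's inequality to the second step we get
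\[
|\beta_k(\omega)|\le\E\Big(1-\frac{12c_mV}{\lfloor d/2\rfloor}\Big)^k\le\E e^{-tV},\qquad t=\frac{24c_mk}{d}\le1.
\]

Now we expose the matching, after adding a dummy element if $d$ is odd. At each stage we take an unexposed element of $E$ and reveal its partner. This can be done at least $\lceil|E|/2\rceil$ times. Let $u$ and $v$ count the unexposed elements of $E$ and of $[d]\setminus E$. A stage lowers $u$ by at least one and $v$ by at most one, so $v\ge u$ throughout. Hence, given the past, the revealed partner lies in $[d]\setminus E$ with probability at least $v/(u+v)\ge1/2$. Therefore
\[
\E e^{-tV}\le\Big(\frac{1+e^{-t}}2\Big)^{|E|/2}\le e^{-t|E|/8}\le e^{-c_mkN(\omega)/d}.\qedhere
\]
\end{proof}

\begin{Lem}\label{differences}
Let $L\in\N$ and $k\in\N_0$ satisfy $k+L\le d/2$. If $1$ is a most frequent value of $\omega\in U_m^d$ and $\delta=N(\omega)/d$, then
\[
|\Delta^L\beta_k(\omega)|\lesssim_L\delta^Le^{-c_mk\delta}.
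\]
\end{Lem}
\begin{proof}
Expanding the first product below shows that
\[
\Delta^L\beta_k(\omega)=\E_{\sigma\in\Sym(d)}\prod_{i=1}^L(\omega_{\sigma(i)}-1)\prod_{i=L+1}^{L+k}\omega_{\sigma(i)}.
\]
The first product is bounded by $2^L$. It vanishes unless $\omega_{\sigma(i)}\ne1$ for all $i\in[L]$, an event of probability at most $\delta^L$. Condition on $\sigma(1),\ldots,\sigma(L)$ in this event. The remaining coordinates form a vector $\omega'\in U_m^{d-L}$ with $N(\omega')=N(\omega)-L$, and the second product has mean $\beta_k(\omega')$. Since $k\le(d-L)/2$, Lemma \ref{decay} gives
\[
|\beta_k(\omega')|\le e^{-c_mk(N(\omega)-L)/d}\le e^Le^{-c_mk\delta}.\qedhere
\]
\end{proof}

\subsection{Ces\`aro means}
Define
\[
\mathcal CF=\max_{0\le k\le d}\frac1{k+1}\sum_{l=0}^k\cT_l|F|.
\]
\begin{Lem}\label{cesaro}
For $p\in(1,\infty)$ we have $\|\mathcal CF\|_p\le\frac p{p-1}\|F\|_p$.
\end{Lem}
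\begin{proof}
Equip $Y\times\Sym(d)$ with the product of $\nu$ and the uniform probability measure. Let $\tau\in\Sym(d)$ be the cycle $i\mapsto i+1\pmod d$. The bijection
\[
\Phi(y,\sigma)=(T_{\sigma(1)}y,\sigma\circ\tau)
\]
preserves the measure. Put $\widetilde F(y,\sigma)=|F(y)|$. For $0\le l\le d$ we have $\widetilde F(\Phi^l(y,\sigma))=|F(T^{\sigma([l])}y)|$, whose average over $\sigma$ is $\cT_l|F|(y)$. Thus
\[
\mathcal CF(y)\le\E_{\sigma\in\Sym(d)}\sup_{k\ge0}\frac1{k+1}\sum_{l=0}^k\widetilde F(\Phi^l(y,\sigma)).
\]
The ergodic maximal operator of a measure preserving map of a $\sigma$-finite space has norm at most $p/(p-1)$ on $L^p$, see \cite[Section 1.6]{Kre}. Jensen's inequality completes the proof.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{two letters}]
The case $p=\infty$ is trivial, so by interpolation we may take $p\in(1,2]$. We have $\cT_kF=\cT'_{d-k}(F\circ T^{[d]})$, where $\cT'$ is built from the maps $T_i^{-1}$. Hence it is enough to consider $k\le d/2$, and all maxima below are over this range. Put $p_0=(1+p)/2$, define $\theta\in(0,1]$ by $1/p=(1-\theta)/p_0+\theta/2$, and fix an integer $L>1/\theta$. Implied constants may depend on $m$ and $p$.

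For $j\in\N_0$ let $M=M(j,k)=\lfloor2^{-j}k/(2mL)\rfloor$ and
\[
\mathcal R_k^j=\E_{u\in[M]}\sum_{l=0}^L(-1)^l\binom Ll\cT_{k-lmu},\qquad \mathcal V_k^j=\cT_k-\mathcal R_k^j,
\]
with $\mathcal R_k^j=0$ if $M=0$. We claim that
\begin{equation}\label{two bounds}
\Big\|\max_k|\mathcal V_k^jF|\Big\|_{p_0}\lesssim2^j\|F\|_{p_0},\qquad
\Big\|\max_k|\mathcal R_k^jF|\Big\|_2\lesssim2^{-j(L-1)}\|F\|_2.
\end{equation}
Assume this for a moment. Since $\mathcal V_k^j-\mathcal V_k^{j-1}=\mathcal R_k^{j-1}-\mathcal R_k^j$, interpolation gives
\[
\Big\|\max_k|(\mathcal V_k^j-\mathcal V_k^{j-1})F|\Big\|_p\lesssim2^{j(1-\theta L)}\|F\|_p,
\]
which is summable over $j\in\N$. Moreover $\mathcal V_k^j=\cT_k$ for large $j$, and $\max_k|\mathcal V_k^0F|$ is controlled by \eqref{pointwise} below and Lemma \ref{cesaro}. So the proposition follows from \eqref{two bounds}.

\smallskip\noindent\textbf{1) The first bound in \eqref{two bounds}.}
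By Lemma \ref{cesaro} it suffices to show that
\begin{equation}\label{pointwise}
|\mathcal V_k^jF|\lesssim2^j\,\mathcal CF.
\end{equation}
If $M=0$, then $k+1\lesssim2^j$ and $|\mathcal V_k^jF|=|\cT_kF|\le(k+1)\mathcal CF$. If $M\ge1$, then the term $l=0$ cancels in $\mathcal V_k^j$. For each $l\ge1$ the indices $k-lmu$, $u\in[M]$, are distinct and lie in $[0,k]$. Thus $|\mathcal V_k^jF|\le2^L\frac{k+1}M\mathcal CF$, and $\frac{k+1}M\lesssim2^j$.

\smallskip\noindent\textbf{2) The second bound in \eqref{two bounds}.}
Assign to each $\omega\in U_m^d$ one of its most frequent values. Grouping the eigenspaces accordingly gives an orthogonal decomposition $F=\sum_{\zeta\in U_m}F_\zeta$. It plays the role of the splitting between frequencies near $0$ and near $1/2$ in \cite{BMSW,Ni}. Put
\[
a_l^\zeta=\zeta^{-l}\cT_lF_\zeta,\qquad
G^2=\sum_{\zeta\in U_m}\sum_{1\le l\le d/2-L}l^{2L-1}|\Delta^La_l^\zeta|^2.
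\]
We have $\zeta^{-l}\beta_l(\omega)=\beta_l(\zeta^{-1}\omega)$. So orthogonality and Lemma \ref{differences} yield
\[
\|G\|_2^2\lesssim\|F\|_2^2\sup_{0\le\delta\le1}\sum_{l\ge1}l^{2L-1}\delta^{2L}e^{-2c_ml\delta}\lesssim\|F\|_2^2.
\]
Let $h=mu$ with $u\in[M]$, so that $\zeta^h=1$ and $Lh\le2^{-j}k/2$. Then
\begin{align*}
\sum_{l=0}^L(-1)^l\binom Ll\cT_{k-lh}F
&=\sum_\zeta\zeta^k\sum_{l=0}^L(-1)^l\binom Lla^\zeta_{k-lh}\\
&=\sum_\zeta\zeta^k\sum_{0\le i_1,\ldots,i_L<h}\Delta^La^\zeta_{k-Lh+i_1+\cdots+i_L}.
\end{align*}
The indices in the last sum lie in $[k/2,k-L]$, and each occurs at most $h^{L-1}$ times. By the Cauchy--Schwarz inequality the whole expression is
\[
\lesssim h^{L-1}\Big(\sum_{k/2\le l\le k}l^{1-2L}\Big)^{1/2}G\lesssim(h/k)^{L-1}G\lesssim2^{-j(L-1)}G.
\]
Averaging over $u$ gives $\max_k|\mathcal R_k^jF|\lesssim2^{-j(L-1)}G$, as required.
\end{proof}

\section{Maximal function over all orbits}
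\subsection{Reduction to blocks}
The next lemma lets each letter vary only inside its own block of coordinates. No commutativity is assumed.

\begin{Lem}\label{blocks}
Let $K\in\N$, $p\in[1,\infty]$, and let $A_0,\ldots,A_K$ be doubly stochastic kernels on a countable set. If $B\ge1$ and $C_p(A_i,A_j)\le B$ for all $i\neq j$, then
\[
C_p(A_0,\ldots,A_K)\le(K+1)\big(3(K+1)^2B\big)^K.
\]
\end{Lem}
\begin{proof}
If $d<(K+1)^2$, there are at most $(K+1)^{2K}$ operators $\cD_{\on}$, and each is a contraction. So let
\[
b=\lfloor d/(K+1)^2\rfloor\ge1.
\]
At the cost of a factor $K+1$ we may restrict to those $\on$ whose largest entry is $n_0$. Then $n_0\ge d/(K+1)\ge Kb$. For $j\in[K]$ write
\[
n_j=q_jb+r_j,\qquad 0\le r_j<b.
\]
As $q_j\le d/b\le2(K+1)^2$, there are at most $(3(K+1)^2)^K$ possible vectors $q=(q_1,\ldots,q_K)$. We fix one of them and bound the maximum over the corresponding $\on$.

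Choose uniformly at random an ordered partition of $[d]$ into sets $I_0,\ldots,I_K$, $J_1,\ldots,J_K$ with
\[
|I_j|=q_jb,\qquad|J_j|=b\qquad(j\in[K]).
\]
This is possible because $d-\sum_j(q_j+1)b\ge n_0-Kb\ge0$. The law of the partition depends on $q$, but not on $r_1,\ldots,r_K$.

Next form a word. Write the letter $j$ on $I_j$ for $0\le j\le K$. Independently for $j\in[K]$, write $j$ on a uniform $r_j$-element subset of $J_j$ and $0$ on the rest of $J_j$. This word belongs to $O(\on)$ and its law is permutation invariant, so it is uniform on $O(\on)$. Consequently
\[
\cD_{\on}=\E\big[\,\mathcal U\,\cD^{(1)}_{r_1}\cdots\cD^{(K)}_{r_K}\big],
\]
with the average taken over the partition. Here $\mathcal U$ applies $A_j$ in each coordinate of $I_j$, $0\le j\le K$. The operator $\cD^{(j)}_r$ is $\cD_{(b-r,r)}$ for the pair $(A_0,A_j)$, acting in the coordinates of $J_j$.

Put $\cD_*^{(j)}g=\max_r|\cD_r^{(j)}g|$. By Fubini's theorem this operator has norm at most $B$ on $\ell^p(X^d)$. All kernels are nonnegative, hence
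\[
|\cD_{\on}f|\le\E\big[\,\mathcal U\,\cD_*^{(1)}\cdots\cD_*^{(K)}|f|\,\big].
\]
The right-hand side does not depend on $r_1,\ldots,r_K$, and its norm is at most $B^K\|f\|_p$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{groups}]
We may assume that $|H|\ge2$. Use the elements of $H$ as letters, with $A_gf(x)=f(gx)$. A permutation invariant measure on $H^d$ is a convex combination of uniform measures on orbits. Thus $\sup_\mu|\cA_\mu f|=\max_{\on}|\cD_{\on}f|$.

By Lemma \ref{blocks} it suffices to bound $C_p(A_g,A_h)$. Let $Y=X^d$ carry the counting measure, and let $T_i$ act by $g^{-1}h$ in the $i$-th coordinate, so that $T_i^{|H|}=\mathrm{id}$. For $F(x)=f(gx_1,\ldots,gx_d)$ we have $\cD_{(d-k,k)}f=\cT_kF$ and $\|F\|_p=\|f\|_p$. Now apply Proposition \ref{two letters} with $m=|H|$.
\end{proof}

For commuting kernels one can always take $m=2$.
\begin{Prop}\label{commuting}
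If $A_0,\ldots,A_K$ are commuting symmetric doubly stochastic kernels on a countable set $X$ and $p\in(1,\infty]$, then $C_p(A_0,\ldots,A_K)\lesssim_{K,p}1$.
\end{Prop}
\begin{proof}
By Lemma \ref{blocks} it suffices to treat two kernels $A,A'$. Put
\[
\nu_0(y,y')=\sum_{x\in X}A(x,y)A'(x,y')=(AA')(y,y').
\]
This measure on $X^2$ is symmetric, and both its marginals are the counting measure. Let $\nu=\nu_0^{\otimes d}$, let $Y$ be its support, and let $T_i$ exchange $y_i$ with $y_i'$. The function $F(y,y')=f(y)$ satisfies $\|F\|_{L^p(\nu)}=\|f\|_p$. By Jensen's inequality the positive operator
\[
\Pi G(x)=\sum_{(y,y')\in Y}G(y,y')\prod_{i=1}^dA(x_i,y_i)A'(x_i,y_i')
\]
is a contraction from $L^p(\nu)$ to $\ell^p(X^d)$. Since $\cD_{(d-k,k)}f=\Pi\cT_kF$, we get $\max_k|\cD_{(d-k,k)}f|\le\Pi(\max_k|\cT_kF|)$. Proposition \ref{two letters} with $m=2$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all sets}]
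Lemma \ref{reduction} gives
\[
\max_{W\in\mathcal W_d}|\cM_Wf|\le\max_{\on}|\cD_{\on}f|\le\sup_\mu|\cA_\mu f|
\]
with $H=\Sym(X)$. The first statement follows from Theorem \ref{groups}. For the second, apply Proposition \ref{commuting} to the kernels \eqref{distance kernels}.
\end{proof}

\begin{Rem}
For $\Gamma=K_m$ we have $D=1$, so the constant in the theorem of \cite{GKK} can be taken independent of $m$. For $X=\Z$ and $A_jf(x)=\frac12(f(x+j)+f(x-j))$, Proposition \ref{commuting} extends \cite[Theorem 1.5]{NW} to all $p>1$ and all orbits.
\end{Rem}

\section{Proofs of Theorems \ref{dichotomy} and \ref{rate}}
Here $\Gamma$ is an arbitrary finite connected graph and $p\in[1,\infty)$.
\begin{Lem}\label{lower}
We have $\|\cS_*^d\|_{p\to p}\ge\|P_z\|_{p\to p}^d$ for $z>0$, and $\|\cM_*^d\|_{p\to p}\ge\|P_z\|_{p\to p}^d$ for $z\in(0,1]$.
\end{Lem}
\begin{proof}
For fixed $x$ the probability $P_z^{\otimes d}(x,y)$ is proportional to $z^{\rho_d(x,y)}$. So $P_z^{\otimes d}f(x)$ is a convex combination of averages over spheres centered at $x$. If $z\le1$, the weights are nonincreasing in the distance, and it is also a convex combination of averages over balls. Now test on $f=g^{\otimes d}$, where $g$ attains the norm of $P_z$.
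\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The first part is Theorem \ref{all sets} for the sets $W=\{w:\sum_iw_i=r\}$.

If $\Gamma$ is not sphere regular, the polynomials $Z_x$ are not all equal. Choose $z\in(0,1)$ for which $x\mapsto Z_x(z)$ is not constant, and let $y$ maximize this function. Then
\[
\sum_{x\in X}P_z(x,y)=\sum_{x\in X}\frac{z^{\rho(x,y)}}{Z_x(z)}>\sum_{x\in X}\frac{z^{\rho(x,y)}}{Z_y(z)}=1.
\]
Let $g_t=1+t\mathbf 1_{\{y\}}$. At $t=0$ the function $\|P_zg_t\|_p^p-\|g_t\|_p^p$ vanishes and has derivative $p(\sum_xP_z(x,y)-1)>0$. Hence $\gamma=\|P_z\|_{p\to p}>1$, and Lemma \ref{lower} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
By Lemma \ref{lower} only the upper bounds are needed. Fix $x\in X^d$ and put $R=\max_y\rho_d(x,y)$, $a_l=|S_l(x)|$ and $Q=d|X|$. The distances from a vertex of $\Gamma$ fill an interval of integers. So for $0\le l<R$ every point of $S_l(x)$ can be moved to $S_{l+1}(x)$ by changing one coordinate, and conversely. Counting these moves gives
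\begin{equation}\label{ratio}
Q^{-1}\le a_{l+1}/a_l\le Q.
\end{equation}

For $z\in[\frac1{2Q},2Q]$ let $\pi_z$ be the law of $\rho_d(x,y)$ when $y$ has law $P_z^{\otimes d}(x,\cdot)$. Thus $\pi_z(l)$ is proportional to $a_lz^l$, and the mean $\lambda(z)$ of $\pi_z$ is continuous and increasing in $z$. Since $\pi_z$ is the law of a sum of $d$ independent variables with values in $[0,D]$, its variance is at most $dD^2/4$. By Chebyshev's inequality some $l$ with $|l-\lambda(z)|\le D\sqrt d$ satisfies $\pi_z(l)\ge(4D\sqrt d)^{-1}$. By \eqref{ratio} consecutive values of $\pi_z$ differ by a factor of at most $2Q^2$. Hence for integers $r\in[0,R]$
\begin{equation}\label{local}
|r-\lambda(z)|\le2\implies\pi_z(r)\ge\vartheta_d:=(4D\sqrt d)^{-1}(2Q^2)^{-D\sqrt d-2}.
\end{equation}

For $z=\frac1{2Q}$ we have $\pi_z(l)\le2^{-l}$, so $\lambda(z)\le2$. In the same way $\lambda(2Q)\ge R-2$. Thus for every integer $r\in[0,R]$ we can pick $z=z(x,r)$ with $|r-\lambda(z)|\le2$. Then \eqref{local} gives
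\[
\E_{y\in S_r(x)}|f(y)|\le\vartheta_d^{-1}P_z^{\otimes d}|f|(x).
\]

If $z\le1$, the same bound holds for the average over $B_r(x)$, because on this ball $P_z^{\otimes d}(x,y)\ge\pi_z(r)/a_r\ge\vartheta_d/|B_r(x)|$. If $z>1$, then $\lambda(1)\le r+2$, and \eqref{local} applies to the parameter $1$ and the radius $\min(r,\lceil\lambda(1)\rceil)$. It shows that $|B_r(x)|\ge\vartheta_d|X|^d$. In this case the average of $|f|$ over $B_r(x)$ is at most $\vartheta_d^{-1}P_1^{\otimes d}|f|(x)$.

The number $z(x,r)$ can be chosen to depend only on $r$ and on the $\Sym(d)$-orbit of $x$. It then takes at most $(dD+1)(d+1)^{|X|}$ values. Summing over them and using $\|P_z^{\otimes d}\|_{p\to p}\le\|P_z\|_{p\to p}^d$ we obtain
\[
\|\cS_*^d\|_{p\to p}\le\vartheta_d^{-1}(dD+1)(d+1)^{|X|}\sup_{z>0}\|P_z\|_{p\to p}^d.
\]
The same holds for $\cM_*^d$ with the supremum over $z\in(0,1]$. As $\vartheta_d^{1/d}\to1$, the proof is complete.
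\end{proof}

\section{Euclidean spheres in $\Z^d$}\label{sec lattice}
We now prove Theorem \ref{lattice}. By interpolation with $p=\infty$ we may assume that $p\in(1,2]$. By the theorem of \cite{MSW} quoted in the introduction we may discard finitely many dimensions, so we take $d$ large in terms of $p$. We write $\widehat f(\xi)=\sum_xf(x)e(x\cdot\xi)$.

\subsection{Small-scale regime}
For $0<r<1$ let $\gamma_r$ be the probability density on $\Z^d$ proportional to $r^{|x|^2}$, and let $\mathcal Gf=\sup_r\gamma_r*|f|$. We need two known results.
\begin{Thm}[{\cite[Theorem 1.1]{MSzW2}}]\label{gaussian}
For every $p\in(1,\infty]$ we have $\|\mathcal Gf\|_p\lesssim_p\|f\|_p$.
\end{Thm}
\begin{Prop}[{\cite[Proposition 5]{HNW}}]\label{approx}
Let $d\ge5$, $1\le n\le d^4$ and $N\in\N$. There is a finite linear combination of kernels $\gamma_r(x)$ and $(-1)^{x_1+\cdots+x_d}\gamma_r(x)$, with coefficients of total modulus $O_N(1)$, whose multiplier differs from that of $\cE_n$ by $O_N(\min(n,d)^{-N})$, uniformly in $\xi$.
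\end{Prop}
We argue as in \cite[Section 2.1]{HNW}. The main terms in Proposition \ref{approx} are pointwise $O_N(\mathcal Gf)$. The remainders have norm $O_N(1)$ on $\ell^1$. For $N$ large in terms of $p$ they therefore have norm $O_p(\min(n,d)^{-4})$ on $\ell^p$. Summing the remainders over $n$ gives
\begin{equation}\label{small}
\Big\|\max_{n\le d^4}|\cE_nf|\Big\|_p\lesssim_p\|f\|_p.
\end{equation}

\subsection{Large-scale regime}
We use the circle method as in \cite{MSW}. The point is to interpolate separately at each point of each arc, where the kernel is still dominated by a Gaussian. For $n>d^4$ and $\alpha\in\R/\Z$ put
\[
\varepsilon=\varepsilon_n=\frac d{2\pi n},\qquad g_{n,\alpha}(x)=\varepsilon^{d/2}e^{-\pi\varepsilon|x|^2}e(\alpha|x|^2).
\]
Orthogonality gives
\begin{equation}\label{circle}
\cE_nf=\frac1{I_n}\int_0^1(g_{n,\alpha}*f)\,e(-n\alpha)\,d\alpha,\qquad
I_n=\int_0^1\widehat g_{n,\alpha}(0)e(-n\alpha)\,d\alpha.
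\end{equation}
We have $\varepsilon^{1/2}\sum_ke^{-\pi\varepsilon k^2}=\sum_ke^{-\pi k^2/\varepsilon}$ and $\varepsilon<d^{-3}$, so
\begin{equation}\label{domination}
|g_{n,\alpha}*f|\lesssim\mathcal Gf.
\end{equation}

For a reduced fraction $a/q\in\mathbb Q/\Z$ and $s\in\R$ write
\[
\alpha=\frac aq+\frac{s\varepsilon}2,\qquad\kappa=q^2(1+s^2)\varepsilon,\qquad
q_*=\frac q{\gcd(q,2)},\qquad R=q_*\sqrt{1+s^2}.
\]
By Dirichlet's theorem with denominators $q\le\varepsilon^{-1/2}$, every $\alpha$ has such a representation with $\kappa\le5$. Poisson summation gives
\begin{equation}\label{poisson}
\widehat g_{n,\alpha}(\xi)=\prod_{j=1}^d\Big((1-is)^{-1/2}\sum_{b\in\Z}G(b)\,e^{-\pi(1+is)(q\xi_j-b)^2/\kappa}\Big).
\end{equation}
Here $G(b)=\E_{l\in[q]}e((al^2+bl)/q)$ is a Gauss sum, and $|G(b)|\le q_*^{-1/2}$. For fixed $a/q$ and $s$ define
\[
\mathcal N_{a/q,s}f=\sup\big\{|g_{n,\,a/q+s\varepsilon_n/2}*f|:n>d^4,\ \kappa\le5\big\}.
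\]

\begin{Lem}\label{arcs}
For $d\ge256$ we have $\|\mathcal N_{a/q,s}\|_{2\to2}\lesssim R^{-d/8}$.
\end{Lem}
\begin{proof}
Note that $1/\kappa=n/\Lambda$, where $\Lambda=dq^2(1+s^2)/(2\pi)\le dR^2$.

\smallskip\noindent\textbf{Case 1) $1/d<\kappa\le5$.}
Then $d^4<n<d^2R^2$. So $R>d$, and there are at most $R^4$ such $n$. Each factor in \eqref{poisson} is at most $(1+\sqrt5)R^{-1/2}\le R^{-1/4}$ in modulus. By Plancherel's theorem these $n$ contribute at most $R^{4-d/4}\le R^{-d/8}$.

\smallskip\noindent\textbf{Case 2) $\kappa\le1/d$.}
Write $q\xi=b+\eta$ with $b\in\Z^d$ and $\eta\in[-1/2,1/2)^d$. In the $j$-th factor of \eqref{poisson} the terms other than $b_j$ contribute $O(R^{-1/2}e^{-\pi/(4\kappa)})$. Since $de^{-\pi/(4\kappa)}\lesssim e^{-1/(2\kappa)}$, we obtain
\begin{equation}\label{one bump}
\widehat g_{n,\alpha}(\xi)=u(\xi)\,e^{-\pi(1+is)|\eta|^2/\kappa}+O\big(R^{-d/2}e^{-1/(2\kappa)}\big),
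\end{equation}
where $u(\xi)=(1-is)^{-d/2}\prod_jG(b_j)$. The function $u$ does not depend on $n$, and $|u|\le R^{-d/2}$. The error terms contribute $O(R^{2-d/2})$, because
\[
\sum_{n\ge d\Lambda}e^{-n/(2\Lambda)}\lesssim(1+\Lambda)e^{-d/2}\lesssim R^2.
\]

It remains to show that the multipliers $e^{-t(1+is)|\eta|^2}$, $t>0$, have a maximal operator of norm $O(1+|s|)=O(R)$ on $\ell^2$. The multipliers $\exp(-t\sum_j\sin^2(\pi q\xi_j))$ define a symmetric diffusion semigroup. Its maximal operator is bounded on $\ell^2$ by an absolute constant \cite[p.~73]{St2}. Since $4|\eta|^2\le\sum_j\sin^2(\pi q\xi_j)\le\pi^2|\eta|^2$, the difference $m_t$ of the two multipliers satisfies
\[
|m_t|+|t\partial_tm_t|\lesssim(1+|s|)\,t|\eta|^2e^{-t|\eta|^2}.
\]
For $C^1$ functions with $F(0^+)=0$ we have $\sup_t|F(t)|^2\le\int_0^\infty(|F|^2+|tF'|^2)\frac{dt}t$. Together with Plancherel's theorem this gives the required bound for $m_t$.
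\end{proof}

\begin{Lem}\label{count}
For large $d$ and $n>d^4$ we have $I_n\gtrsim\varepsilon/\sqrt d$.
\end{Lem}
\begin{proof}
This is a form of the lattice point count in \cite{MSzW1}, and we include the short argument. On the arcs $|\alpha|\le\varepsilon/2$ and $|\alpha-1/2|\le\varepsilon/2$ we use \eqref{one bump} at $\xi=0$. For $a/q=1/2$ we have $G(0)=0$, so the second arc contributes $O(\varepsilon e^{-d/2})$. Up to $O(\varepsilon2^{-d/8})$ the first arc contributes
\[
\frac\varepsilon2\int_\R(1-is)^{-d/2}e^{-isd/2}\,ds=\pi\varepsilon\,\frac{(d/2)^{d/2-1}e^{-d/2}}{\Gamma(d/2)}\gtrsim\frac\varepsilon{\sqrt d}.
\]
Here $\Gamma$ is Euler's function, and we used Fourier inversion for the gamma density and Stirling's formula.

Every other $\alpha$ has a representation with $\kappa\le5$ and $R\ge\sqrt2$. Lemma \ref{arcs} implies that $\|\widehat g_{n,\alpha}\|_\infty\lesssim R^{-d/8}\le2^{-d/32}R^{-d/16}$ there. So these $\alpha$ contribute
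\[
\lesssim\varepsilon2^{-d/32}\sum_{q\ge1}q\int_\R R^{-d/16}\,ds\lesssim\varepsilon2^{-d/32}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
By \eqref{circle} and Lemma \ref{count},
\[
\sup_{n>d^4}|\cE_nf|\lesssim\sqrt d\,\sum_{a/q}\int_\R\mathcal N_{a/q,s}f\,ds.
\]
Let $p_0=(1+p)/2$ and $1/p=(1-\theta)/p_0+\theta/2$. By \eqref{domination} and Theorem \ref{gaussian} we have $\|\mathcal N_{a/q,s}\|_{p_0\to p_0}\lesssim_p1$. Interpolation with Lemma \ref{arcs} gives $\|\mathcal N_{a/q,s}\|_{p\to p}\lesssim_pR^{-\theta d/8}$. Hence, once $\theta d\ge48$,
\[
\Big\|\sup_{n>d^4}|\cE_nf|\Big\|_p\lesssim_p\sqrt d\,\Big(\sum_{q\ge1}q\,q_*^{-\theta d/8}\Big)\Big(\int_\R(1+s^2)^{-\theta d/16}\,ds\Big)\|f\|_p\lesssim_p\|f\|_p.
\]
Combined with \eqref{small}, this proves the theorem.
\end{proof}

\end{document}
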